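\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Bootstrap percolation on high-dimensional lattices obeys Maxwell's rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{60K35, 60C05, 82C44}

\begin{document}
\begin{abstract}
In bootstrap percolation with random thresholds, a vertex becomes infected when the number of its infected neighbours reaches its threshold. Mean-field theory predicts that the density of the infection stops at the first local minimum of an explicit potential. We determine the limit of the final density on $\Z^d$ as $d\to\infty$: it is the \emph{global} minimiser of this potential, whenever the minimiser is unique and initial infections have positive probability.

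As a consequence, the hysteresis loop of the zero-temperature random field Ising model on $\Z^d$ collapses as $d\to\infty$. We also show that the critical density for $k$-core percolation on $\Z^d$ is $(k+O(\sqrt k\log k))/d$, uniformly in $2\le k\le d$. For large $k$ this is asymptotically twice the value on the regular tree of the same degree.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and background}

Give the vertices $x$ of a graph independent, identically distributed \emph{thresholds} $\theta_x\in\{0,1,2,\dots,\infty\}$. \emph{Bootstrap percolation} with these thresholds is defined by
\[
A_0=\{x:\theta_x=0\},\qquad A_{t+1}=A_t\cup\{x:|N(x)\cap A_t|\ge\theta_x\},\qquad A_\infty=\bigcup_{t}A_t .
\]
The vertices of $A_t$ are \emph{infected} at time $t$, and the others are \emph{healthy}. Thresholds in $\{0,r\}$ give the $r$-neighbour process. On $\Z^d$ with $r=2d-k+1$, the complement of $A_\infty$ is the \emph{$k$-core} of the initially healthy set, that is, its largest subset inducing minimum degree at least $k$. This is the form in which Chalupa, Leath and Reich \cite{CLR} introduced the model. Discretised Gaussian thresholds give the zero-temperature random field Ising model, proposed by Sethna et al.\ \cite{Sethna} as a model of magnetic hysteresis.

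On a large complete graph the process is easy to describe \cite{Gran}. If the threshold divided by the degree has distribution function $F$, then each round replaces the infected density $s$ by $F(s)$. Generically, the process therefore stops at the first local minimum of the \emph{potential}
\begin{equation}\label{e:U}
U(s)=\int_0^s\bigl(t-F(t)\bigr)\,dt,\qquad 0\le s\le1 .
\end{equation}
For ordinary percolation and for the Ising model, mean-field calculations give the limiting behaviour on $\Z^d$ as $d\to\infty$. The problem considered here is to find the corresponding limit for bootstrap percolation.

The physics literature contains two competing pictures. Harris and Schwarz \cite{HS} expanded the threshold of bond $k$-core percolation in powers of $1/d$ around its value on the tree, and concluded that the mean-field transition is likely to survive in high dimensions. On the other hand, Nandi, Biroli and Tarjus \cite{NBT} argued that in the random field Ising model rare droplets pre-empt the mean-field transition, which is replaced by the depinning of an interface. Rizzo \cite{Rizzo} argued that the mean-field $k$-core transition is destroyed in the same way. This second picture leaves open where depinning takes place.

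Rigorous results mostly concern a single threshold $r\le d$. Schonmann \cite{Sch}, extending work of van Enter \cite{vE}, proved that any positive initial density then infects all of $\Z^d$. In contrast, Balogh, Bollob\'as and Morris \cite{BBM} showed that majority bootstrap percolation has the mean-field critical probability $1/2+o(1)$ on hypercubes and on tori that are not too large. Collares, Erde, Geisler and Kang \cite{CEGK} sharpened the estimate for the hypercube and extended it to a class of graphs of superexponential order. The passage between the two regimes was found recently by Koval and Peres.

\begin{theorem}[{\cite[Theorem 1.1]{KP}}]
Let $n\ge3$ and $\alpha=\min\{1,(\log_2^*n)/d\}$. As $d\to\infty$, the critical probability of the $d$-neighbour process on the torus $\Z_n^d$ is $\frac{1-\alpha}{2-\alpha}+o(1)$.
\end{theorem}

Thresholds above $d$ cause a new difficulty, since some finite sets then stay healthy forever and obstruct growing droplets. Growth through sparse obstacles was established by Gravner and Holroyd \cite{GH} for $r=2$ and $d\ge3$. Further results on sparse obstacles, by Gravner, Hartarsky, Holroyd, Sivakoff and Szab\'o, are announced in \cite{DYZ}. For the random field Ising model, Ding, Yang and Zhuang proved the following.

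\begin{theorem}[{\cite[Theorem 1.3]{DYZ}, informal}]
Let $d\in\{2,3\}$ and let the coupling between neighbours be $1$. As the disorder tends to zero, most spins flip when the external field is close to $2\sqrt d/(1+\sqrt d)$.
\end{theorem}

These results require obstacles to be absent or rare. To our knowledge, the high-dimensional limit has not been determined when a positive proportion of the thresholds exceed $d$, even for the $k$-core.

\subsection{Our contribution}

We show that the limit is obtained by minimising the potential globally. In other words, the process chooses between solutions of $s=F(s)$ by Maxwell's equal-area rule.

\begin{theorem}\label{t:main}
For each $d$, consider bootstrap percolation on $\Z^d$ with i.i.d.\ thresholds such that $\PP(\theta_0=0)>0$. Suppose that $\min\{\theta_0/2d,1\}$ converges in distribution as $d\to\infty$, and let $F$ be the limiting distribution function. If the potential \eqref{e:U} has a unique minimiser $s^*\in[0,1]$, then
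\[
\lim_{d\to\infty}\PP(0\in A_\infty)=s^* .
\]
\end{theorem}

No regularity of $F$ is assumed, and $\PP(\theta_0=0)$ may tend to zero at any rate.

Our first application is to hysteresis. Fix $\kappa>0$ and let $(h_x)_{x\in\Z^d}$ be independent $\mathcal N(0,\kappa^2)$ variables. All spins start at $-1$, and an external field $M$ is raised from $-\infty$. The spin at $x$ flips to $+1$ as soon as $M+h_x$ plus the average of its neighbouring spins is non-negative. Let $m_d^\uparrow(M)$ be the mean spin once all flips possible at field $M$ have occurred. Define $m_d^\downarrow(M)$ symmetrically, by starting at $+1$ and lowering the field. On the complete graph the two curves enclose a loop whenever $\kappa<\sqrt{2/\pi}$, see \cite{Sethna}. On the lattice the loop disappears in the limit.

\begin{theorem}\label{t:rfim}
For all $\kappa>0$ and $M\ne0$,
\[
\lim_{d\to\infty}m_d^\uparrow(M)=\lim_{d\to\infty}m_d^\downarrow(M)=m,
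\]
where $m$ is the unique solution of $m=\E[\operatorname{sign}(m+M+h_0)]$ that has the sign of $M$.
\end{theorem}

Our second application is to the original model of \cite{CLR}. Let $p_c(d,k)$ be the infimum of the densities at which the $k$-core of site percolation on $\Z^d$ almost surely has an infinite component. Schonmann's theorem gives $p_c(d,k)=1$ for $d<k\le2d$. We treat the remaining range.

\begin{theorem}\label{t:core}
There is an absolute constant $C$ such that, for all $2\le k\le d$,
\[
\bigl|d\cdot p_c(d,k)-k\bigr|\le C\sqrt k\log k .
\]
\end{theorem}

Thus $p_c(d,k)=(1+o(1))k/d$ as $k\to\infty$, however large $d$ is compared with $k$. On the $2d$-regular tree, the recursion of \cite{CLR} gives $(1+o(1))k/2d$.

\subsection{Key proof techniques}

The main task is to prove that the infection gets past local minima of $U$. We first imagine sweeping through the lattice in a prescribed order, and bound the damage done by vertices with atypical neighbourhoods. Here we use the key idea of \cite{CEGK}, which builds on \cite{BBM}. We dominate the damage by a process with a lower threshold, and show that a late infection has a large witness. Witnesses whose neighbourhoods overlap heavily satisfy weak concentration bounds, but they are correspondingly few. In \cite{CEGK} the overlap is measured by cherries, and we measure it by edges (Lemmas \ref{l:count} and \ref{l:witness}). The resulting superexponential bound starts a multi-scale argument, in the spirit of the proof by Bramson and Gray \cite{BG} of Toom's stability theorem \cite{Toom}.

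Next, linear programming duality shows that Maxwell's rule provides a successful sweep in every direction. In some directions the sweep has infinite tied layers, and these must be filled from rare seeds. We do this by induction on the number of ties, which generalises the face-by-face induction of \cite{Sch}. That a travelling front can move a threshold to the Maxwell point is known from spatially coupled codes \cite{KRU,YJNP}. There, however, the seed is built into the system, and the front moves along a one-dimensional chain of mean-field systems.

The matching upper bound comes from a comparison with the ground state.

\subsection{Organisation of the paper}

Section \ref{s:pre} contains tools and counting lemmas. Section \ref{s:shadow} analyses a single sweep, and Section \ref{s:growth} shows that the true process does as well as a sweep. We prove Theorem \ref{t:main} in Section \ref{s:main} and Theorems \ref{t:rfim} and \ref{t:core} in Section \ref{s:app}. Section \ref{s:disc} lists what remains open.

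\section{Preliminaries}\label{s:pre}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the $\ell^\infty$ norm and $Q(x,n)=\{y\in\Z^d:\|y-x\|\le n\}$. Diameters are measured in $\|\cdot\|$. The letter $\be$ ranges over the $2d$ neighbours of the origin, and $e(X)$ is the number of edges spanned by $X\subseteq\Z^d$. A quantity is $O(n^{-\infty})$ if it is $O(n^{-c})$ for every $c$ as $n\to\infty$, with the dimension and the model fixed.

\subsection{Probabilistic tools}

We use Harris's inequality, Bernstein's inequality, and a combination of symmetrisation and contraction \cite[Lemma 6.3 and Theorem 4.12]{LT}. The last two read as follows.

\begin{lemma}\label{l:bern}
Let $\zeta$ be a sum of independent random variables with values in $[0,c]$, and suppose $\E\zeta\le\mu$. Then $\PP(|\zeta-\E\zeta|\ge t)\le2\exp(-t^2/3c\mu)$ for $0\le t\le\mu$.
\end{lemma}

\begin{lemma}\label{l:contr}
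Let $\mathcal G\subseteq\R^n$ be finite, let $\phi_1,\dots,\phi_n$ be independent random $1$-Lipschitz functions vanishing at $0$, and let $\omega$ be uniform on $\{-1,1\}^n$. Then
\[
\E\max_{g\in\mathcal G}\sum_i\bigl(\phi_i(g_i)-\E\phi_i(g_i)\bigr)\le4\,\E\max_{g\in\mathcal G}|\omega\cdot g| .
\]
\end{lemma}

\subsection{Small subsets of the lattice}

\begin{lemma}\label{l:small}
Let $X\subseteq\Z^d$ be finite and non-empty.
\begin{enumerate}
\item[(a)] $e(X)\le|X|\log_2|X|$.
\item[(b)] If $d$ is large and $|X|\le d^5$, then at most $d^{1/4}|X|$ vertices outside $X$ have $100$ or more neighbours in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a subgraph of $\Z^d$ containing a vertex $v$, and let $W_i$ be the set of its vertices at lattice distance $i$ from $v$. Such a vertex has at most $i$ neighbours at distance $i-1$ and none at distance $i$. So if all vertices of $W_i$ have degree at least $\delta_i$ in the subgraph, then
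\begin{equation}\label{e:sphere}
(i+1)|W_{i+1}|\ge(\delta_i-i)|W_i| .
\end{equation}
In particular, a subgraph of minimum degree $\delta$ has at least $\sum_i\binom\delta i=2^\delta$ vertices. Part (a) follows by repeatedly deleting a vertex of minimum degree.

For (b), let $Y$ be the set in question, put $t=d^{1/4}$, and suppose that $|Y|>t|X|$. In the bipartite graph between $X$ and $Y$, repeatedly delete vertices of $Y$ of degree below $50$ and vertices of $X$ of degree below $50t$. Fewer than $100|Y|$ edges are lost, so some component survives. Apply \eqref{e:sphere} in it with $v\in X$. By parity $W_i\subseteq X$ for even $i$, and we obtain $|X|\ge|W_{42}|\ge t^{21}/42!>d^5$, a contradiction.
\end{proof}

A connected set can be extended by $q$ vertices to a connected set of size at most $n$ in at most
\begin{equation}\label{e:animal}
\binom{2dn}{q}\le(2d)^q\exp(n)
\end{equation}
ways. Indeed, a search of the extension queries at most $2dn$ vertices, and is determined by which queries succeed. The next lemma shows that sets with many edges are much rarer.

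\begin{lemma}\label{l:count}
Let $d$ be large, $n\le d^5$ and $b\ge2\cdot10^4$. A given vertex $v$ lies in at most $(2d)^{n-1}\exp(4n-bn/40)$ connected sets $X$ with $|X|=n$ and $e(X)\ge bn$.
\end{lemma}

\begin{proof}
Let $X'$ be the $10^4$-core of such a set $X$. By Lemma \ref{l:small}(a) we have $bn\le10^4n+5|X'|\log_2d$, and so $|X'|\ge bn/(10\log_2d)$.

Select each vertex of $X'$ independently with probability $1/20$, and then add the vertices of $X'$ with fewer than $100$ selected neighbours. By Chebyshev's inequality, each vertex is added with probability at most $1/20$. Hence there is $R\subseteq X'$ with $|R|\le|X'|/10$ such that every vertex of $X'\setminus R$ has at least $100$ neighbours in $R$.

Starting from $X_1=R\cup\{v\}$, we enlarge $X_1$ until it is connected. Assign to each vertex of $X_1$ its own component of $X_1$, and to each vertex of $X'\setminus X_1$ an adjacent component. Take a path in $X$ between two components. Among its vertices in $X_1\cup X'$, two consecutive ones are assigned different components. Adding the subpath between them reduces the number of components and uses at most two vertices of $X'$. At the end, $|X_1\cap X'|\le3|R|+1\le|X'|/2$. Thus $Y=X'\setminus X_1$ has at least $bn/(20\log_2d)$ vertices, each with at least $100$ neighbours in $X_1$.

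Now fix $|X_1|$ and $|Y|$, in at most $n^2\le\exp(n)$ ways, and choose $X_1$, then $Y$, then the rest of $X$. We bound the first and last choices by \eqref{e:animal}. By Lemma \ref{l:small}(b) there are at most $(d^{1/4}n)^{|Y|}/|Y|!\le d^{|Y|/4}\exp(n)$ choices for $Y$. The product of the three bounds is at most $(2d)^{n-1}\exp(3n)\,d^{-3|Y|/4}$, and $d^{-3|Y|/4}\le2^{-3bn/80}\le\exp(-bn/40)$.
\end{proof}

\section{Defects and their shadows}\label{s:shadow}

In this section and the next, $\lambda_0$ is a large absolute constant, and $\lambda$ is a parameter with
\begin{equation}\label{e:standing}
\lambda_0\le\lambda\le3d\qquad\text{and}\qquad\PP(\theta_0\ne0)<p\coloneqq\lambda/2d .
\end{equation}
In particular $d$ is large. We allow $p>1$, since $p$ serves only as an upper bound. Put
\[
\gamma=\bigl\lceil1000\sqrt\lambda\log\lambda\bigr\rceil .
\]
A vertex is \emph{occupied} if its threshold is non-zero. We fix $J\subseteq\{1,\dots,2d\}$ and write $V=\{x:\theta_x\in J\}$.

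A \emph{ranking} is a map $\tau\colon\Z^d\times J\to\R^m$ of the form $\tau(x,j)=Wx+s_j$, where $W$ is linear and $\R^m$ is ordered lexicographically. For $x\in V$ we write $\tau(x)=\tau(x,\theta_x)$, and we think of this as the time at which we try to infect $x$. For \emph{adjacent} $x,y\in V$ we write $y\prec x$ if $\tau(y)<\tau(x)$, and $y\approx x$ if $\tau(y)=\tau(x)$.

For $x\in V$, let $n_1(x)$ be the number of occupied neighbours of $x$, and let $n_2(x)$ be the number of $y\prec x$. We call $x$ a \emph{defect} if
\[
\bigl|n_i(x)-\E[n_i(x)\mid\theta_x]\bigr|>\gamma\qquad\text{for $i=1$ or $i=2$},
\]
and write $D$ for the set of defects. The \emph{shadow} $S$ is obtained from $D$ by repeatedly adding every $x\in V$ that has at least $2\gamma$ neighbours $y\prec x$ in the current set.

\begin{lemma}\label{l:shadow}
For every ranking, $\PP(0\in S)\le1/d$. The probability that $0$ lies in a component of $S$ of diameter at least $n$ is $O(n^{-\infty})$.
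\end{lemma}

\subsection{The local estimate}

We compare the shadow with a process that ignores the ranking and has half the threshold:
\[
B_0=D,\qquad B_{t+1}=B_t\cup\{x\in V:|N(x)\cap B_t|\ge\gamma\}.
\]
A \emph{witness} is a finite connected set $X\subseteq V$ with $e(X)\ge\gamma|X\setminus D|$.

\begin{lemma}\label{l:witness}
For $1\le N\le2d^4$, a given vertex $v$ lies in a witness of size $N$ with probability at most $3p\lambda^{-3N}$.
\end{lemma}

\begin{proof}
Put $b=200\log\lambda$. Let $\mathcal D$ be the event that $v$ lies in a connected set $X'$ of occupied vertices with $N\le|X'|\le2N$ and $e(X')\ge b|X'|$. By Lemma \ref{l:count},
\[
\PP(\mathcal D)\le\sum_{n\ge N}p\lambda^{n-1}\exp(4n)\lambda^{-5n}\le2p\lambda^{-3N}.
\]

Suppose that $\mathcal D$ fails and that $X\ni v$ is a witness of size $N$. Then $e(X)<bN\le\gamma N/2$, so $X$ contains at least $N/2$ defects. Hence there are $i\in\{1,2\}$ and a set $X_0\subseteq X$ of at least $N/8$ vertices at which $n_i$ deviates by more than $\gamma$ in the same direction. Let $\zeta_y$ be the contribution of the vertex $y$ to $\sum_{x\in X_0}n_i(x)$, and let $\mu_y$ be its contribution to $\sum_{x\in X_0}\E[n_i(x)\mid\theta_x]$. Then
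\begin{equation}\label{e:dev}
\Bigl|\sum_y(\zeta_y-\mu_y)\Bigr|\ge\gamma N/8 .
\end{equation}
Note that $0\le\zeta_y\le|N(y)\cap X|$, that $\zeta_y=0$ unless $y$ is occupied, and that $0\le\mu_y\le p|N(y)\cap X|$.

Let $Y$ be the set of vertices outside $X$ with more than $2b$ neighbours in $X$. Fewer than $N$ of them are occupied, since adding $N$ occupied ones to $X$ would show that $\mathcal D$ holds. So $X$ and the occupied vertices of $Y$ span at most $2bN$ edges, and $\sum_{y\in X\cup Y}\zeta_y\le4bN$. By Lemma \ref{l:small} and $\lambda\le3d$,
\[
\sum_{y\in X\cup Y}\mu_y\le2p\cdot e(X\cup Y)\le12\lambda d^{-3/4}N\log_2d\le\sqrt\lambda\,N .
\]
Thus \eqref{e:dev} implies
\begin{equation}\label{e:light}
\Bigl|\sum_{y\notin X\cup Y}(\zeta_y-\mu_y)\Bigr|\ge\gamma N/10 .
\end{equation}

Now fix $X$, $X_0$ and $i$, and condition on the thresholds in $X$, with $X\subseteq V$. The variables $\zeta_y$ in \eqref{e:light} are independent and lie in $[0,2b]$. Their means are the $\mu_y$, whose sum is at most $\lambda N$. By Lemma \ref{l:bern}, the probability of \eqref{e:light} is at most $2\exp(-\gamma^2N/600b\lambda)\le2\lambda^{-8N}$. By \eqref{e:animal}, the expected number of connected occupied sets $X\ni v$ of size $N$ is at most $p\lambda^N\exp(N)$, and there are at most $2^{N+1}$ choices of $(X_0,i)$. The total is at most $p\lambda^{-3N}$.
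\end{proof}

Put $T=d^3$. A vertex is \emph{crowded} if it lies in a connected subset of $B_{T+1}$ with $T$ vertices. This depends only on the thresholds within distance $2T+1$. Every vertex of $B_{t+1}\setminus B_t$ has a neighbour in $B_t\setminus B_{t-1}$, where $B_{-1}=\varnothing$, so all vertices of $B_{T+1}\setminus B_T$ are crowded. Consequently,
\begin{equation}\label{e:crowded}
\text{a vertex of $V\setminus B_T$ that is not crowded has fewer than $\gamma$ neighbours in $B_T$.}
\end{equation}

\begin{lemma}\label{l:local}
We have $\PP(0\text{ is crowded})\le\exp(-d^3)$ and $\PP(0\in B_{T+1})\le1/2d$.
\end{lemma}

\begin{proof}
We use the stopping argument of Aizenman and Lebowitz \cite{AL}. A connected subset of $B_{T+1}$ of size $T$ containing $0$ can be covered by adding vertices of $Q(0,2T)$ one at a time, each being a defect or a vertex of $V$ with at least $\gamma$ previously added neighbours. At all times, every component of the added set is a witness. The first component to reach size $T$ has at most $2dT$ vertices. By Lemma \ref{l:witness},
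\[
\PP(0\text{ is crowded})\le(4T+1)^d\sum_{N\ge T}3p\lambda^{-3N}\le\exp(-d^3).
\]
If $0\in B_{T+1}$ is not crowded, then its component in $B_{T+1}$ is a witness of size less than $T$. This has probability at most $6p\lambda^{-3}=3/(d\lambda^2)$.
\end{proof}

\subsection{Larger scales}

We first replace $\tau$ by a real ranking of controlled size. Consider the following inequalities in the unknowns $w\in\R^d$ and $s\in\R^J$:
\[
s_j-s_l-w\cdot\be\ge1\qquad\text{whenever }\tau(\be,l)<\tau(0,j).
\]
They have a solution, given by a large multiple of $\sum_i\eps^i\tau_i$ for small $\eps$. A feasible system of linear inequalities has a solution whose non-zero coordinates are quotients of subdeterminants of the augmented matrix. Here there are at most $3d$ unknowns, and the rows are integer vectors of length at most $2$. By Hadamard's inequality we can thus fix a solution with all coordinates at most $2^{3d}$ in absolute value. With $\Lambda=2^{4d}$ it satisfies
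\begin{equation}\label{e:w}
|w\cdot v|\le\Lambda\|v\|\ \text{ for all }v,\qquad w\cdot(x_0-x_n)\ge n-\Lambda\ \text{ whenever }x_n\prec\dots\prec x_0 .
\end{equation}

Let $L_0=\Lambda^3$ and $L_{n+1}=\Lambda^{n+3}L_n$. A vertex $x$ is \emph{$0$-bad} if $Q(x,L_0)$ contains a crowded vertex. It is \emph{$(n+1)$-bad} if $Q(x,L_{n+1})$ contains $n$-bad vertices $y,y'$ with $\|y-y'\|>4L_n$. Whether $x$ is $n$-bad depends only on the thresholds in $Q(x,2L_n)$, so the probabilities $\eps_n$ of these events satisfy $\eps_{n+1}\le(3L_{n+1})^{2d}\eps_n^2$. Lemma \ref{l:local} gives $\eps_0\le\exp(-d^3/2)$. Since $\log L_{n+1}=O(d(n+1)^2)$, we obtain $2^{-n}\log\eps_n\le-d^3/2+O(d^2)$, and so
\begin{equation}\label{e:bad}
\eps_n\le\exp(-2^nd^3/3).
\end{equation}

A finite connected set $K\subseteq V$ is \emph{self-supporting} if every $x\in K\setminus D$ has at least $2\gamma$ neighbours $y\prec x$ in $K$. Every finite connected subset of $S$ is contained in such a set. We show that, away from bad vertices, one can descend through $K$ while keeping any chosen coordinate almost fixed. Define
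\[
\delta_n=21\Lambda^{-n-2},\qquad\alpha_n=\frac34-\sum_{m<n}\delta_m\ge\frac12,\qquad\beta_n=\Lambda^{-2}+\sum_{m<n}\delta_m\le23\Lambda^{-2}.
\]

\begin{claim}\label{c:descend}
Let $K$ be self-supporting with $\diam K\ge L_n$, let $x\in K$ be a vertex that is not $n$-bad, and let $1\le i\le d$. Then there is $y\in K$ with
\[
\|y-x\|\le L_n,\qquad w\cdot(x-y)\ge\alpha_nL_n,\qquad|y_i-x_i|\le\beta_nL_n .
\]
\end{claim}

\begin{proof}
Let $n=0$. As $x$ is not crowded, there is a vertex of $K\setminus B_T$ within distance $T$ of $x$. By \eqref{e:crowded}, every $u\in(K\setminus B_T)\cap Q(x,L_0)$ has more than $\gamma$ neighbours $u'\prec u$ in $K\setminus B_T$, and so has one with $u'_i=u_i$. After $L_0-T$ such steps we reach a vertex $y$ with $|y_i-x_i|\le T\le\beta_0L_0$. By \eqref{e:w}, also $w\cdot(x-y)\ge L_0-T-\Lambda-\Lambda T\ge\alpha_0L_0$.

Suppose that the claim holds for $n$. Write $\ell=L_n$, and call the move that it provides an \emph{$i$-step}. Let $\diam K\ge L_{n+1}$ and let $x\in K$ not be $(n+1)$-bad. Then all $n$-bad vertices of $Q(x,L_{n+1})$ lie in one box $Q(z,4\ell)$. Starting at $x$, we make $\Lambda^{n+3}-21\Lambda$ successive $i$-steps. If we find ourselves at an $n$-bad vertex, we insert the following detour.

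Since $K$ is connected and has large diameter, it contains a vertex $u$ with $\|u-z\|=5\ell$, say with $|u_{i'}-z_{i'}|=5\ell$. Jump to $u$ and make $20\Lambda$ successive $i'$-steps. These stay outside $Q(z,4\ell)$, because $20\Lambda\beta_n<1$. They end at a vertex $u'$ with
\[
w\cdot u'\le w\cdot z+5\Lambda\ell-10\Lambda\ell<\min\{w\cdot y:y\in Q(z,4\ell)\}.
\]
So the detour decreases the inner product with $w$, and we never return to $Q(z,4\ell)$.

There is therefore at most one detour, and its moves have total length at most $21\Lambda\ell=\delta_nL_{n+1}$. In particular the whole walk stays in $Q(x,L_{n+1})$, so all its steps are available. Its endpoint satisfies the claim for $n+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:shadow}]
If $K$ is self-supporting and $L_n\le\diam K<L_{n+1}$, then by Claim \ref{c:descend} a vertex minimising $w\cdot x$ over $K$ is $n$-bad. By \eqref{e:bad}, the origin lies in a self-supporting set of diameter at least $L_m$ with probability at most
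\[
\sum_{n\ge m}(3L_{n+1})^d\eps_n\le\exp(-2^md^3/4)=O(L_{m+1}^{-\infty}).
\]
This proves the second assertion. Suppose next that $0\notin B_T$ lies in a self-supporting set $K$ of diameter less than $L_0$. A vertex minimising $\tau$ over $K\setminus B_T$ is crowded by \eqref{e:crowded}, so the origin is $0$-bad. Hence $\PP(0\in S)\le1/2d+\eps_0+\exp(-d^3/4)\le1/d$.
\end{proof}

\section{Growth from rare seeds}\label{s:growth}

Write $a_j=\PP(\theta_0=j)$ and $a(I)=\sum_{j\in I}a_j$. For $I\subseteq\{1,\dots,2d\}$ define
\[
\cE(I)=\sum_{j\in I}a_j(j+5\gamma)-d\bigl(a_0+a(I)\bigr)^2 .
\]

\begin{theorem}\label{t:key}
Assume \eqref{e:standing} and $a_0>0$. Let $J\subseteq\{1\le j\le2d:a_j>0\}$ satisfy $\cE(J)\le\cE(I)$ for all $I\subseteq J$. Then $\PP(0\in V\setminus A_\infty)\le1/d$, and almost surely all components of $V\setminus A_\infty$ are finite.
\end{theorem}

We may assume that $J\ne\varnothing$. In this section implied constants may depend on $d$ and on the threshold distribution.

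\subsection{Admissible patterns}

A \emph{fractional orientation} assigns a number $o(j,l,\be)\in[0,1]$ to every triple with $j,l\in J$, so that $o(j,l,\be)+o(l,j,-\be)=1$. It measures how far a vertex of threshold $j$ may rely on a neighbour of threshold $l$ in direction $\be$. Put
\[
\deg_j(o)=2da_0+\sum_{l\in J}\sum_\be a_l\,o(j,l,\be).
\]
The following is a weighted form of the classical criterion for score sequences of tournaments.

\begin{lemma}\label{l:orient}
Some fractional orientation has $\deg_j(o)\ge j+5\gamma$ for all $j\in J$.
\end{lemma}

\begin{proof}
By the minimax theorem it suffices, given weights $t_j\ge0$, to find $o$ such that $\sum_jt_ja_j(\deg_j(o)-j-5\gamma)\ge0$. Let $o(j,l,\be)$ be $1$, $1/2$ or $0$ according as $t_l<t_j$, $t_l=t_j$ or $t_l>t_j$. For $c\ge0$ and $I=\{j:t_j>c\}$ we have
\[
\sum_{j\in I}a_j\deg_j(o)=2d\,a(I)\bigl(a_0+a(J\setminus I)\bigr)+d\,a(I)^2 .
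\]
Hence $\sum_{j\in I}a_j(\deg_j(o)-j-5\gamma)=\cE(J\setminus I)-\cE(J)\ge0$. Now integrate over $c$.
\end{proof}

We next set aside some of the initial infections. Fix a small $\eta\in(0,a_0)$. The thresholds can be generated by first sampling them with probabilities $(a_j-\eta\mathbf 1_{j=0})/(1-\eta)$, and then resetting them to $0$ on an independent $\eta$-random set $Z$ of \emph{seeds}. For the rest of this section, $\theta$, $a_j$, $V$, $\deg_j$ and all shadows refer to the thresholds \emph{before} resetting. The set $V\setminus A_\infty$ is unaffected by this convention. If $\eta$ is small enough, then \eqref{e:standing} still holds, and by Lemma \ref{l:orient} some fractional orientation satisfies
\begin{equation}\label{e:feasible}
\deg_j(o)\ge j+4\gamma+1\qquad\text{for all }j\in J .
\end{equation}

The \emph{pattern} of a ranking records, for every triple $(j,l,\be)$, whether $\tau(\be,l)$ is less than, equal to or greater than $\tau(0,j)$. Equalities are called \emph{ties}. There are finitely many patterns, and a pattern $\pi$ determines the relations $\prec$ and $\approx$ and the shadow $S_\pi$. We say that
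\begin{itemize}
\item $\pi$ is \emph{admissible} if some $o$ satisfying \eqref{e:feasible} has $o(j,l,\be)=1$ whenever $\tau(\be,l)<\tau(0,j)$;
\item $\pi$ is \emph{complete} if it is admissible and, for all $j,l$, at most one $\be$ gives a tie;
\item $\pi'$ \emph{refines} $\pi$ if every strict comparison of $\pi$ also holds in $\pi'$.
\end{itemize}
The \emph{trivial} pattern, which has only ties, is admissible. If $\pi$ is complete, then
\[
\E[2d-n_1(x)+n_2(x)\mid\theta_x=j]\ge\deg_j(o)-1\ge j+4\gamma .
\]
So for complete $\pi$, by the definition of the shadow,
\begin{equation}\label{e:sweep}
\text{each $x\in V\setminus S_\pi$ has at least $\theta_x$ neighbours $y$ with $\theta_y=0$, or with $y\prec x$ and $y\notin S_\pi$.}
\end{equation}

Let $\pi$ be the pattern of $\tau$, and let $\sigma(x,j)=w\cdot x+s_j$ be a real ranking. The \emph{tilt} of $\pi$ by $\sigma$ is the pattern of $(\tau,\sigma)$. It breaks the ties of $\pi$ according to the signs of the \emph{increments} $w\cdot\be+s_l-s_j$. Let $\nu=2d|J|^2$ be the number of triples.

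\begin{lemma}\label{l:tilt}
Let $\pi$ be admissible and let $w\in\R^d$ be a unit vector.
\begin{enumerate}
\item[(a)] There is $s\in[0,4d]^J$ such that the tilt of $\pi$ by $w\cdot x+s_j$ is admissible.
\item[(b)] For all large $r$ there are $g\in[r^{-2\nu}/2,1]$ and $\sigma(x,j)=w'\cdot x+s'_j$ such that the tilt of $\pi$ by $\sigma$ is admissible, every non-zero increment of $\sigma$ has absolute value at least $g$, $|w'-w|=O(g/r^2)$ and $s'_j=O(1)$. The bounds are uniform in $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the fractional orientations that respect the strict comparisons of $\pi$. They have one free variable in $[0,1]$ for each tied pair $\{(j,l,\be),(l,j,-\be)\}$. Among those satisfying \eqref{e:feasible}, let $o$ maximise $-\sum_{j,l,\be}a_ja_l\,o(j,l,\be)\,w\cdot\be$. By linear programming duality, with multipliers $2a_js_j$ for the constraints \eqref{e:feasible}, the same $o$ maximises
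\[
\sum_{j,l,\be}a_ja_l\,o(j,l,\be)\,(2s_j-w\cdot\be)
\]
when these constraints are dropped. The free variable $o(j,l,\be)$ has coefficient $2a_ja_l(s_j-s_l-w\cdot\be)$ here. It therefore equals $1$ whenever $w\cdot\be+s_l<s_j$, and the tilt is admissible. Finally, shrinking every gap longer than $2$ between consecutive values of $s$ to length $2$ changes the sign of no increment. After a translation we have $s\in[0,4d]^J$.

(b) Take $s$ from (a). For some $0\le i\le\nu$, no increment has absolute value in $(r^{-2i-2},r^{-2i}]$. Put $g=r^{-2i}/2$. The increments are linear forms in $(w,s)$. Project $(w,s)$ orthogonally onto the common kernel of those of absolute value at most $r^{-2i-2}$. As there are finitely many forms, this moves $(w,s)$ by $O(g/r^2)$. The other increments keep their signs and have absolute value at least $g$. Every strict comparison of the new tilt holds in the old one, so the new tilt is admissible.
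\end{proof}

Applying (a) to the $d$ coordinate vectors in turn shows that every admissible pattern has a complete refinement. For admissible $\pi$ we may thus define
\[
\Sigma_\pi=\bigcap\{S_{\pi^*}:\pi^*\text{ is a complete refinement of }\pi\}.
\]
If an admissible $\pi'$ refines $\pi$, then $\Sigma_\pi\subseteq\Sigma_{\pi'}$.

\subsection{Filling a tied layer}

Let $\pi$ be admissible, and let $H\subseteq V$ be connected under $\approx$. We think of $H$ as a healthy part of a layer that is being filled. A neighbour $y$ \emph{helps} $x\in H$ if
\[
\theta_y=0,\qquad\text{or}\qquad y\prec x\text{ and }y\notin\Sigma_\pi,\qquad\text{or}\qquad y\approx x\text{ and }y\notin H .
\]
We call $H$ \emph{$\pi$-stable in} a box $Q$ if every $x\in H\cap Q$ lies outside $Z$ and has fewer than $\theta_x$ helpers. A vertex $x$ is \emph{$(\pi,n)$-stuck} if $x\in H\setminus\Sigma_\pi$ for some $H$ that is $\pi$-stable in $Q(x,n)$. Given $\theta$, this event is decreasing in $Z$. It is determined by $\theta$, $Z$ and the shadows inside $Q(x,n+1)$, since $H$ can be replaced by the $\approx$-component of $x$ in $H\cap Q(x,n+1)$.

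\begin{lemma}\label{l:stuck}
For every admissible $\pi$, the origin is $(\pi,n)$-stuck with probability $O(n^{-\infty})$.
\end{lemma}

We prepare for the proof with three deterministic claims.

\begin{claim}\label{c:finite}
If $H$ is $\pi$-stable in a box $Q$ and $H\subseteq Q$, then $H\subseteq\Sigma_\pi$.
\end{claim}

\begin{proof}
Otherwise $H\not\subseteq S_{\pi^*}$ for some complete refinement $\pi^*$. Choose $x\in H\setminus S_{\pi^*}$ minimising a ranking with pattern $\pi^*$, and apply \eqref{e:sweep} to $\pi^*$. The neighbours that it provides lie outside $\Sigma_\pi$, and outside $H$ by minimality. Those in $V$ satisfy $y\prec x$ or $y\approx x$ in $\pi$. So $x$ has at least $\theta_x$ helpers, a contradiction.
\end{proof}

\begin{claim}\label{c:step}
Let $\sigma$ and $g$ be as in Lemma \ref{l:tilt}(b), and let $\pi'$ be the tilt of $\pi$ by $\sigma$. Suppose that $H$ is $\pi$-stable in $Q(x,r)$, and that $x\in H\setminus\Sigma_{\pi'}$ is not $(\pi',r)$-stuck. Then there is $y\in H\setminus\Sigma_{\pi'}$ with $\|y-x\|\le r+1$ and $\sigma(y)\le\sigma(x)-g$.
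\end{claim}

\begin{proof}
Write $\prec'$ and $\approx'$ for the relations of $\pi'$, and let $H'$ be the $\approx'$-component of $x$ in $H$. It is not $\pi'$-stable in $Q(x,r)$. So some $u\in H'\cap Q(x,r)$ has a neighbour $y$ that helps it for $(\pi',H')$ but not for $(\pi,H)$. Clearly $\theta_y\ne0$. If $y\approx'u$ and $y\notin H'$, then $y\approx u$ and $y\notin H$, which is excluded. Hence $y\prec'u$ and $y\notin\Sigma_{\pi'}$. As $\Sigma_\pi\subseteq\Sigma_{\pi'}$, we cannot have $y\prec u$. So $y\approx u$, and therefore $y\in H$ and $\sigma(y)\le\sigma(u)-g=\sigma(x)-g$.
\end{proof}

Join $(x,j)$ to $(x+\be,l)$ whenever $(j,l,\be)$ is a tie of $\pi$, and call the components of this graph on $\Z^d\times J$ the \emph{layers} of $\pi$. Identifying $x\in V$ with $(x,\theta_x)$, every $\approx$-connected set lies in one layer. For a positive integer $R$ put $r=\lfloor R^{1/(4\nu+5)}\rfloor$, and let $G(z,R)$ be the event that
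\begin{enumerate}
\item[(i)] no vertex of $Q(z,2R)$ is $(\pi',r)$-stuck for any admissible refinement $\pi'\ne\pi$ of $\pi$;
\item[(ii)] for all complete $\pi^*$, the components of $S_{\pi^*}$ meeting $Q(z,2R)$ have diameter at most $r$.
\end{enumerate}

\begin{claim}\label{c:ball}
Let $R$ be large and suppose that $G(z,R)$ holds. Let $H$ be $\pi$-stable in $Q(z,2R)$, and suppose that its layer contains $(z,j)$ for some $j$. Then the Euclidean distance from $z$ to $H\setminus\Sigma_\pi$ does not lie in $[R,R+1)$.
\end{claim}

\begin{proof}
Suppose that it does, and that it is attained at $x$. Apply Lemma \ref{l:tilt}(b) with $w=(x-z)/|x-z|$, and let $\pi'$ be the resulting tilt. Since $\sigma(x)-\sigma(z,j)=w'\cdot(x-z)+O(1)>0$, the function $\sigma$ is not constant on the layer. Hence $\pi'\ne\pi$.

There is $x_0\in H\setminus\Sigma_{\pi'}$ with $\|x_0-x\|\le r+1$. For otherwise, by (ii), the connected set $H$ would lie in the component of $x$ in $\Sigma_{\pi'}$, and Claim \ref{c:finite} would give $x\in\Sigma_\pi$.

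Starting from $x_0$, apply Claim \ref{c:step} a total of $m=\lceil r^2/g\rceil$ times. The displacement is at all times $O(mr)=O(r^{2\nu+3})=o(R)$, so (i) justifies each application. We reach a vertex $x+v\in H\setminus\Sigma_{\pi'}\subseteq H\setminus\Sigma_\pi$ with $w'\cdot v\le-mg+O(r)$. Consequently
\[
w\cdot v\le-mg+O(r)+O(g/r^2)\cdot O(mr)\le-r^2/2,
\]
and
\[
|x+v-z|^2\le|x-z|^2-Rr^2+O(r^{4\nu+6})<|x-z|^2,
\]
because $R\ge r^{4\nu+5}$. This contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:stuck}]
We use induction on the number of ties of $\pi$. Fix $j\in J$ and consider the event that $\theta_0=j$ and the origin is $(\pi,n)$-stuck. If the layer of $(0,j)$ is finite, then this event is empty for large $n$ by Claim \ref{c:finite}. This covers the case of no ties. If the layer is infinite, then two of its elements have the same second entry, so it is invariant under translation by some non-zero $h\in\Z^d$.

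By the induction hypothesis and Lemma \ref{l:shadow}, the event $G(z,R)$ fails with probability $O(R^{-\infty})$. Fix $R_0$ such that Claim \ref{c:ball} applies for $R\ge R_0$ and these probabilities sum to at most $1/2$ over $R\ge R_0$. Put $N=\lfloor n^{1/3}\rfloor$. Call $z$ a \emph{source} if $Q(z,R_0)\subseteq Z$ and $G(z,R)$ holds for all $R_0\le R\le N$. Given $\theta$, all these events are increasing in $Z$. By Harris's inequality, $z$ is a source with probability at least $c=\eta^{|Q(0,R_0)|}/2$, which does not depend on $n$.

Let $z_i=10iNh$ for $1\le i\le N$. Whether $z_i$ is a source is determined by $\theta$, $Z$ and the shadows inside $Q(z_i,3N)$. Let $E_i$ be the event obtained by using instead the shadows generated within $Q(z_i,4N)$ from the defects in that box. Then $E_i$ depends only on $\theta$ and $Z$ in $Q(z_i,4N+1)$, so the events $E_i$ are independent. A local shadow is contained in the true one, and contains each of its components that lies in $Q(z_i,4N)$. By Lemma \ref{l:shadow} the two agree on $Q(z_i,3N)$ except with probability $O(N^{-\infty})$. So the probability that no $z_i$ is a source is at most $(1-c/2)^N+O(N^{-\infty})$.

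Thus, except with probability $O(n^{-\infty})$, some $z_i$ is a source and also satisfies $G(z_i,R)$ for all $N\le R\le n/4$. Suppose that this happens, that $\theta_0=j$, and that $H\ni0$ is $\pi$-stable in $Q(0,n)$. The layer of $H$ contains $(z_i,j)$, and $Q(z_i,n/2)\subseteq Q(0,n)$ since $|z_i|=o(n)$. The set $H$ avoids the box of seeds $Q(z_i,R_0)$. By Claim \ref{c:ball}, the distance from $z_i$ to $H\setminus\Sigma_\pi$ is then at least $n/4>|z_i|$. Hence $0\in\Sigma_\pi$, and the origin is not stuck.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:key}]
Let $\pi$ be the trivial pattern and let $H$ be a component of $V\setminus A_\infty$. It contains no seeds, and all helpers of its vertices are infected. So $H$ is $\pi$-stable in every box, and a vertex of $H\setminus\Sigma_\pi$ would be $(\pi,n)$-stuck for every $n$. By Lemma \ref{l:stuck}, almost surely $V\setminus A_\infty\subseteq\Sigma_\pi\subseteq S_{\pi^*}$ for any complete $\pi^*$. Now apply Lemma \ref{l:shadow}.
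\end{proof}

\section{The final density --- Theorem \ref{t:main}}\label{s:main}

We may replace all thresholds above $2d$ by $2d+1$. Put $\xi_x=\theta_x/2d$. The functions $s^2/2-\E(s-\xi_0)_+$ converge to $U$ uniformly on $[0,1]$, and this remains true if $\xi_0$ is changed by a uniformly $o(1)$ amount. Since $s^*$ is unique, minimisers of any such functions on $[0,1]$ tend to $s^*$.

\subsection{The lower bound}

Take $\lambda=3d$, so that \eqref{e:standing} holds and $\gamma=o(d)$. Let $\xi'=\xi_0+5\gamma/2d$ if $\theta_0\ne0$, and $\xi'=0$ otherwise. Then
\[
\frac{\cE(I)}{2d}=\min_{0\le s\le1}\Bigl(\frac{s^2}2-\E\bigl[(s-\xi')\mathbf 1_{\theta_0\in I\cup\{0\}}\bigr]\Bigr),
\]
with the minimum attained at $s=a_0+a(I)$. For fixed $s$, the minimum of the bracket over $I$ is $s^2/2-\E(s-\xi')_+$. So if $J\subseteq\{1\le j\le2d:a_j>0\}$ minimises $\cE$, then $a_0+a(J)$ minimises this last function. Theorem \ref{t:key} gives
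\[
\PP(0\in A_\infty)\ge a_0+a(J)-1/d=s^*-o(1).
\]

\subsection{The upper bound}

Put $\eps=d^{-1/4}$ and $U_\eps(t)=t^2/2-\E(t+\eps-\xi_0)_+$, and let $s$ minimise $U_\eps$ on $\R$. The one-sided derivatives at $s$ show that $s=\PP(\xi_0\le s+\eps)$. In particular $s\in[0,1]$, and so $s=s^*+o(1)$. Let $Q$ be a box with $n$ vertices, and for $Y\subseteq Q$ define
\[
\cH(Y)=\sum_{x\in Y}(\xi_x-\eps)-\frac{e(Y)}{2d}.
\]
The next lemma is a mean-field estimate of a familiar kind, compare \cite{BM}.

\begin{lemma}\label{l:ground}
$\E\min_{Y\subseteq Q}\cH(Y)\ge nU_\eps(s)-4n/\sqrt{2d}$.
\end{lemma}

\begin{proof}
Let $P$ be the adjacency matrix of $Q$ divided by $2d$, and let $P_+$ be its positive spectral part. The eigenvalues of $P_+$ lie in $[0,1]$, and $\operatorname{tr}P_+^2\le\operatorname{tr}P^2\le n/2d$. For $f=\mathbf 1_Y$ and $g=P_+f$ we have $|g|^2\le f\cdot g$, so
\[
\frac{e(Y)}{2d}=\frac{f\cdot Pf}2\le\frac{f\cdot g}2\le f\cdot g-\frac{|g|^2}2 .
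\]
Writing $\psi_x(t)=(t+\eps-\xi_x)_+$, we deduce that
\[
\cH(Y)\ge\sum_x\Bigl(\frac{g_x^2}2-\psi_x(g_x)\Bigr)\ge nU_\eps(s)-\sum_x\bigl(\psi_x(g_x)-\E\psi_x(g_x)\bigr).
\]
Replacing $\psi_x$ by $\psi_x-\psi_x(0)$ does not change the expected maximum of the last sum over $Y$. By Lemma \ref{l:contr}, this expected maximum is at most $4\sqrt n\,\E|P_+\omega|\le4\sqrt{n\operatorname{tr}P_+^2}\le4n/\sqrt{2d}$.
\end{proof}

Keep $d$ fixed and let $n\to\infty$. The set $X=\{x\in Q:\xi_x\le s+\eps\}$ has density $s$, so
\[
\E\cH(X)=n\,\E\bigl[(\xi_0-\eps)\mathbf 1_{\xi_0\le s+\eps}\bigr]-ns^2/2+o(n)=nU_\eps(s)+o(n).
\]
Add the vertices of $(A_\infty\cap Q)\setminus X$ to $X$ one at a time, in order of infection. An interior vertex $x$ of $Q$ has at least $\theta_x$ neighbours present when it is added, so it decreases $\cH$ by at least $\eps$. Each of the $o(n)$ boundary vertices increases $\cH$ by at most $1$. By Lemma \ref{l:ground},
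\[
\eps\,\E|(A_\infty\cap Q)\setminus X|\le4n/\sqrt{2d}+o(n).
\]
Hence $\PP(0\in A_\infty)\le s+4d^{-1/4}$, which tends to $s^*$ as $d\to\infty$. This proves Theorem \ref{t:main}.\qed

\section{Hysteresis and the $k$-core --- Theorems \ref{t:rfim} and \ref{t:core}}\label{s:app}

\begin{proof}[Proof of Theorem \ref{t:rfim}]
A spin with $j$ positive neighbours flips when $j/d-1+M+h_x\ge0$. So the positive spins at field $M$ form the set $A_\infty$ for the thresholds $\theta_x=\max\{0,\lceil d(1-M-h_x)\rceil\}$. These vanish with positive probability, and $F(s)=\PP(2s-1+M+h_0\ge0)$ for $0\le s<1$. In the variable $m=2s-1$,
\[
4U=\frac{m^2}2-\E|m+M+h_0|+\text{const}.
\]
Suppose that $M>0$. For $m>0$ this expression is smaller at $m$ than at $-m$. Its derivative is $m-\E[\operatorname{sign}(m+M+h_0)]$, which is convex on $[0,1]$, negative at $0$ and positive at $1$. So the unique minimiser is the unique positive zero of the derivative. The case $M<0$ is symmetric, and Theorem \ref{t:main} gives the limit of $m_d^\uparrow(M)$. This limit is odd in $M$, and $m_d^\downarrow(M)=-m_d^\uparrow(-M)$.
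\end{proof}

\begin{proof}[Proof of Theorem \ref{t:core}]
Suppose first that $k$ is at least a large constant $k_0$, and take $\lambda=3k$, so that $\gamma=O(\sqrt k\log k)$. In site percolation of density $q$, give the closed vertices threshold $0$ and the open vertices threshold $2d-k+1$. With $J=\{2d-k+1\}$, the $k$-core is $V\setminus A_\infty$. Condition \eqref{e:standing} holds for both densities used below.

If $dq=k-1-5\gamma$, then
\[
\cE(J)-\cE(\varnothing)=q(dq-k+1+5\gamma)=0 .
\]
By Theorem \ref{t:key}, the $k$-core almost surely has no infinite component.

Now let $dq=k+3\gamma$, where we may assume that $q\le1$. Use the ranking given by the sum of the coordinates, for which $n_2(x)$ has conditional mean $k+3\gamma$. Every $x\in V\setminus S$ has at least $k$ neighbours $y\prec x$ in $V\setminus S$. So $V\setminus S$ is contained in the $k$-core, and all its components are infinite. By Lemma \ref{l:shadow} it has density at least $q-1/d>0$, so by ergodicity it is almost surely non-empty. Therefore
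\[
k-1-5\gamma\le d\cdot p_c(d,k)\le k+3\gamma .
\]

Finally, for $k<k_0$ the quantity $d\cdot p_c(d,k)$ is bounded, because either $d<k_0$ or $p_c(d,k)\le p_c(d,k_0)$. These cases are covered by increasing $C$.
\end{proof}

\section{Discussion}\label{s:disc}

Theorem \ref{t:core} gives the leading term of $p_c(d,k)$ only as $k\to\infty$. For fixed $k$ the degrees are not concentrated, and our argument does not identify the constant. Lemma \ref{l:orient} suggests that the answer is governed by orientations.

\begin{question}
Fix $k\ge3$. Does $2d\cdot p_c(d,k)$ converge, as $d\to\infty$, to the supremum of those $c$ for which $G(n,c/n)$ has, with high probability, an orientation with all out-degrees at most $k-1$?
\end{question}

For $\kappa<\sqrt{2/\pi}$, the limiting magnetisation in Theorem \ref{t:rfim} jumps at $M=0$. This does not imply a jump in any fixed dimension, so the question of a global avalanche raised in \cite{DYZ} is not settled by our results.

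\begin{question}
Let $\kappa<\sqrt{2/\pi}$. Is $M\mapsto m_d^\uparrow(M)$ discontinuous for all sufficiently large $d$?
\end{question}

Lastly, the boxes of seeds used in Section \ref{s:growth} are extremely rare. On finite tori we expect the final density to pass from the mean-field value to the Maxwell value as $\log^*n$ grows linearly with $d$, as it does for the $d$-neighbour process \cite{KP}. It would be interesting to find the interpolating curve for a general threshold distribution.

\end{document}
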